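\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RRR}{\mathrm{R}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\genus}{genus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[A short proof of static uniqueness for Kottler black holes]
{A short proof of Static Uniqueness for hyperbolic Kottler black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Neves~\cite{LN}, and later Borghini~\cite{Bor}, proved a static
uniqueness theorem for the Kottler solutions of nonpositive mass. Both proofs
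start from a gradient estimate of Chru\'sciel and Simon. We give a short
self-contained proof, in which the radial coordinate of the model is recovered
from the length of the gradient of the static potential. One elementary identity
then yields both the gradient estimate and the rigidity. The sign of the mass
plays no role in it, so positive masses are covered as well.
\end{abstract}

\maketitle

\section{Introduction}

An asymptotically flat static vacuum black hole must be a Schwarzschild
solution~\cite{Isr,BM}. When the cosmological constant is negative, the natural
models are the Kottler solutions, and the picture is far less complete. For a
conformal infinity of genus at least two, Chru\'sciel and Simon~\cite{CS} reduced
uniqueness, in the range of nonpositive masses, to a Penrose inequality. Lee and
Neves~\cite{LN} established the required inequality by inverse mean curvature
flow, and Borghini~\cite{Bor} then showed that it can be replaced by an
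application of the Divergence Theorem. For nonnegative masses, Harvie and
Wang~\cite{HW} have obtained uniqueness conditionally on a conjectured Penrose
inequality. In this paper we give a simpler proof of Borghini's theorem, working
directly from the field equations.

We begin with the setting, which is that of~\cite{Bor}.

\begin{definition}
A {\em static solution} (with cosmological constant $-3$) consists of a complete
connected smooth Riemannian $3$-manifold $(M,g)$ with compact boundary and a
smooth function $u\geq 0$, vanishing exactly on $\pa M$, such that
\begin{equation}
\label{eq:pb}
u\,\Ric=\D^2u-3\,u\,g\,,\qquad \Delta u=3\,u\,.
\end{equation}
\end{definition}

These equations force the scalar curvature $\RRR$ to equal $-6$. By the
contracted Bianchi identity, the tensor $T=\Ric+3g$ therefore satisfies
\begin{equation}
\label{eq:T}
\D^2u=u\,T\,,\qquad \tr T=3\,,\qquad \dive T=0\,.
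\end{equation}
We write $\nu=\D u/|\D u|$ wherever $\D u\neq0$, and we use $g$ to identify
vectors with covectors. The components of $\pa M$ are the {\em horizons}. Since
$\D^2u=0$ on a horizon, $|\D u|$ is a constant there, called the {\em surface
gravity}. It is not zero, because along a normal geodesic $u$ is a nontrivial
solution of a linear second order equation. Horizons are thus totally geodesic,
and the Gauss equation gives their curvature as
\begin{equation}
\label{eq:gauss}
K=\tfrac12\,\RRR-\Ric(\nu,\nu)=-\,T(\nu,\nu)\,.
\end{equation}

\begin{definition}
A static solution is {\em $\mathscr C^i$-conformally compactifiable}, $i\geq2$,
if up to a $\mathscr C^{i+1}$-diffeomorphism
$M=\overline M\setminus\pa M_\infty$, where $\overline M$ is compact with
boundary $\pa M\sqcup\pa M_\infty$, and if the function $x=1/u$ and the metric
$\bar g=u^{-2}g$ have $\mathscr C^i$ extensions to $\pa M_\infty$, with $x=0$ and
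$dx\neq0$ there. The surface $\pa M_\infty$, with the metric $\hat g$ induced by
$\bar g$, is the {\em conformal infinity}.
\end{definition}

For such a solution $u$ is a proper function. The model examples are the
{\em Kottler solutions}
\begin{equation}
\label{eq:kottler}
M=[a,+\infty)\times\Sigma\,,\qquad
g=\frac{dr\otimes dr}{u^2}+r^2g_\Sigma\,,\qquad
u=\sqrt{\kappa+r^2-\frac{2m}{r}}\,.
\end{equation}
Here $(\Sigma,g_\Sigma)$ is a closed surface of constant curvature $\kappa$, the
parameter $m$ is the {\em mass}, and $a>0$ is the largest zero of $u^2$, which is
required to be simple.

\begin{theorem}[Static Uniqueness]
\label{thm:main}
Consider a $\mathscr C^2$-conformally compactifiable static solution $(M,g,u)$
for which $\hat g$ has constant curvature $-1$, and a horizon $S$ whose surface
gravity $k$ is the largest among all horizons. If
$$
\chi(S)\,\leq\,\chi(\pa M_\infty)\,,
$$
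then $(M,g,u)$ is isometric to a Kottler solution~\eqref{eq:kottler} with
$\kappa=-1$. Its mass is nonpositive if and only if $k\leq1$.
\end{theorem}

\begin{remark}
Since $\chi=2-2\genus$, the topological hypothesis is the condition
$\genus(\pa M_\infty)\leq\genus(S)$ of~\cite[Theorem~1.1]{Bor}. That result is
the case of Theorem~\ref{thm:main} in which the compactification is
$\mathscr C^3$ and $k\leq1$. The problem of removing the bound on $k$ is raised
in~\cite[Section~2]{LN} and in~\cite[Subsection~5.2]{Bor}.
\end{remark}

Apart from textbook formulas of Riemannian geometry, the proof uses only the
Divergence Theorem, the Gauss--Bonnet Theorem and the Strong Maximum Principle.
We need the last one in the following form~\cite[Theorem~3.5]{GT}: {\em a smooth
function $P$ with $\Delta P+\langle\xi,\D P\rangle\geq0$, where $\xi$ is a smooth
vector field, is constant near any interior maximum point.}

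Section~\ref{sec:earlier} compares our argument with the earlier ones and is not
used afterwards. Section~\ref{sec:pr} contains the key identity, from which
Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}. We close with some
comments in Section~\ref{sec:comments}.

\section{The proofs of Lee--Neves and Borghini}
\label{sec:earlier}

Take as a model the Kottler solution with $\kappa=-1$ and surface gravity $k$. On
it, the quantity $W=|\D u|^2$ is a function $W_0(u)$ of the potential. Adapting a
computation of Beig and Simon~\cite{BS}, Chru\'sciel and
Simon~\cite[Section~VII]{CS} proved that on a general solution the difference
$W-W_0(u)$ satisfies an elliptic inequality away from the critical points of $u$.
Its zeroth order coefficient has the sign of the mass of the model. For $k\leq1$
they deduced that $W\leq W_0(u)$, and from this a lower bound for the area $|S|$
and an upper bound for the mass.

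Lee and Neves combine these two bounds with their Penrose inequality. Borghini
quotes the gradient estimate and the lower bound for $|S|$, and finds a matching
upper bound by integrating a divergence, with the help of asymptotic expansions
of $g$ and $u$. This gives $W\equiv W_0(u)$. A second computation, based on the
Bochner formula, shows that $g$ is a warped product, and the classification of
static warped products concludes his proof.

We keep Borghini's plan of bounding $|S|$ from both sides. The two bounds, which
are due to~\cite{CS} and~\cite{Bor}, take only a few lines once the gradient
estimate is known, and we prove them in Proposition~\ref{pro:area}. What we
replace are the two substantial steps, namely the gradient estimate and the
rigidity. Instead of comparing $|\D u|$ with its model value at the same $u$, we
compare $u$ with its model value at the same $|\D u|$. The resulting function $P$
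satisfies an equation with no zeroth order term, obtained by taking a single
divergence. Critical points of $u$ lie outside its domain. Moreover, its right
hand side determines the whole Hessian of $u$ in the equality case, so that no
second computation and no classification theorem are needed.

The use of such functions belongs to the classical $P$-function method,
see~\cite{Spe}. For $m=0$ ours is $|\D u|^2-u^2-1$, and its equation reduces to
the identity used in~\cite{BGH,Wan} to characterize the Anti de Sitter solution.

\section{Pseudo-radial functions}
\label{sec:pr}

Let $k>0$ be the largest surface gravity of a static solution $(M,g,u)$. Let $a$
be the positive root of $3a^2-2ka-1=0$ and put $m=(a^3-a)/2$. The numbers $m$,
$a-1$ and $k-1$ have the same sign. On the Kottler solution with mass $m$ and
$\kappa=-1$, the quantities $u^2$ and $|\D u|$ are given respectively by
$$
f(r)=r^2-1-\frac{2m}{r}\,,\qquad w(r)=r+\frac{m}{r^2}\,,\qquad r\geq a\,.
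$$
We have $f(a)=0$, $w(a)=k$ and
$$
f'=2w\,,\qquad w'=1-\frac{2m}{r^3}=\frac{r^3-a^3+a}{r^3}>0\,,\qquad
w'(a)=\frac1{a^2}\,.
$$
Hence $w$ and $f$ are increasing diffeomorphisms of $[a,+\infty)$ onto
$[k,+\infty)$ and $[0,+\infty)$ respectively. Either of them can be used to
transplant the radial coordinate to $M$.

\begin{definition}
The {\em pseudo-radial functions} $\Psi,\Phi\geq a$ are defined by
$$
f(\Psi)=u^2\quad\text{on }M\,,\qquad\qquad
w(\Phi)=|\D u|\quad\text{on }\{|\D u|\geq k\}\,.
$$
On the latter set we also define $P=f(\Phi)-u^2$.
\end{definition}

The function $\Psi$ is the one of~\cite{BMa,Bor}. It is smooth on $M$, with
\begin{equation}
\label{eq:psi}
w(\Psi)\,\D\Psi=u\,\D u\,.
\end{equation}
The functions $\Phi$ and $P$ are continuous. They are smooth on the open set
$U=\{|\D u|>k\}$, which does not meet $\pa M$ by the choice of $k$.

\begin{proposition}
\label{pro:key}
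Let $\mu=m/\Phi^3$. There is a smooth vector field $\xi$ on $U$ such that
\begin{equation}
\label{eq:key}
\Delta P+\langle\xi,\D P\rangle
=\frac{2u^2}{w'(\Phi)}\,\big|\,T-g-\mu\,(g-3\,\nu\otimes\nu)\,\big|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We evaluate $w,w',w''$ at $\Phi$, so that $w'=1-2\mu$ and $ww''=6\mu(1+\mu)$. We
write $\simeq$ for equality up to a term $\langle\xi,\D P\rangle$ with $\xi$
smooth on $U$. Differentiating $P=f(\Phi)-u^2$ and $|\D u|^2=w^2$, we find
$$
w\,\D\Phi=u\,\D u+\tfrac12\,\D P\,,\qquad u\,T(\D u)=ww'\,\D\Phi\,.
$$
Therefore $\langle\D\Phi,\D u\rangle\simeq uw$ and
\begin{equation}
\label{eq:first}
T(\D u)=w'\,\D u+\frac{w'}{2u}\,\D P\,.
\end{equation}
By~\eqref{eq:T}, the divergence of~\eqref{eq:first} reads
$$
u\,|T|^2\,\simeq\,u\,(3w'+ww'')+\frac{w'}{2u}\,\Delta P
\,=\,u\,(3+6\mu^2)+\frac{w'}{2u}\,\Delta P\,.
$$
The tensor $E=T-g$ is traceless, with $|E|^2=|T|^2-3$, and~\eqref{eq:first} shows
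that $E(\nu,\nu)\simeq-2\mu$. Since $|g-3\,\nu\otimes\nu|^2=6$, we conclude that
\[
\big|E-\mu\,(g-3\,\nu\otimes\nu)\big|^2
=|E|^2+6\mu\,E(\nu,\nu)+6\mu^2
\simeq|T|^2-3-6\mu^2
\simeq\frac{w'}{2u^2}\,\Delta P\,.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We need one fact about the behavior at infinity. For $\mathscr C^3$
compactifications it is contained in~\cite[Subsection~III.A]{CS}. Here is a
direct proof.

\begin{lemma}
\label{lem:infinity}
On a $\mathscr C^2$-conformally compactifiable static solution, the function
$q=|\D u|^2-u^2$ extends continuously to $\pa M_\infty$, where it equals minus
the curvature $\kappa_{\hat g}$ of $\hat g$.
\end{lemma}

\begin{proof}
For $\bar g=u^{-2}g$ and $x=1/u$, the conformal change formulas
and~\eqref{eq:pb} give
\begin{align*}
\overline{\Ric}&=\Ric+\frac{\D^2u}{u}
+\Big(\frac{\Delta u}{u}-2\,\frac{|\D u|^2}{u^2}\Big)g
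=2\,T-2\,\frac{|\D u|^2}{u^2}\,g\,,\\
\overline\D{}^2x&=-\frac{\D^2u}{u^2}+\frac{|\D u|^2}{u^3}\,g
=-\frac x2\,\overline{\Ric}\,.
\end{align*}
By the first line $\overline\RRR=-6q$, so $q$ extends continuously. By the
second, $\pa M_\infty$ is totally geodesic for $\bar g$. Let $n$ be the
$\bar g$-unit normal to the level sets of $x$. Since
$|dx|_{\bar g}^2=1+x^2q$, along the integral curves of $n$, parametrized by $x$,
we have
$$
\frac{d}{dx}\,(x^2q)=2\,\overline\D{}^2x\,(n,n)=-\,x\,\overline{\Ric}(n,n)\,.
$$
Integrating from $0$, dividing by $x^2$ and letting $x\to0$, we get
$\overline{\Ric}(n,n)=-2q$ on $\pa M_\infty$. The Gauss equation now yields
$\kappa_{\hat g}=\frac12\overline\RRR-\overline{\Ric}(n,n)=-3q+2q=-q$.
\end{proof}

From now on $(M,g,u)$ and $S$ are as in Theorem~\ref{thm:main}. The hypothesis on
the Euler characteristics will be used only in the last step.

\begin{proposition}
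\label{pro:grad}
The inequality $|\D u|\leq w(\Psi)$ holds everywhere on $M$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:infinity}, $|\D u|$ and hence $\Phi$ diverge at infinity, and
$$
P=q+f(\Phi)-w(\Phi)^2=q-1-\frac{4m}{\Phi}-\frac{m^2}{\Phi^4}\longrightarrow0\,.
$$
Moreover $P=-u^2\leq0$ where $|\D u|=k$. If $P$ were positive somewhere, its
maximum points would thus form a nonempty compact subset of $U$. This subset
would also be open, by~\eqref{eq:key} and the Strong Maximum Principle. That is
impossible, as $M$ is connected and noncompact.

So on $U$ we have $f(\Phi)\leq u^2=f(\Psi)$, whence $\Phi\leq\Psi$ and
$|\D u|=w(\Phi)\leq w(\Psi)$. Outside $U$ we have $|\D u|\leq k\leq w(\Psi)$.
\end{proof}

\begin{proposition}
\label{pro:area}
The area of $S$ satisfies
\begin{equation}
\label{eq:chain}
-2\pi\chi(S)\,\leq\,\frac{|S|}{a^2}\,\leq\,|\pa M_\infty|_{\hat g}\,,
\end{equation}
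and equality on the right forces $|\D u|\equiv w(\Psi)$.
\end{proposition}

\begin{proof}
The function $|\D u|^2-w(\Psi)^2$ is nonpositive and vanishes on $S$.
By~\eqref{eq:T} and~\eqref{eq:psi}, its derivative in the direction $\nu$ is
$$
2u\,|\D u|\,\big(T(\nu,\nu)-w'(\Psi)\big)\,.
$$
If $T(\nu,\nu)>w'(a)$ at some point of $S$, the function would become positive
along the integral curve of $\nu$ leaving that point. Hence,
by~\eqref{eq:gauss}, $-K\leq w'(a)=a^{-2}$ on $S$, and the Gauss--Bonnet Theorem
gives the left inequality.

Next, from $\Delta u=3u$, $\Psi^3+m=\Psi^2w(\Psi)>0$ and~\eqref{eq:psi} we get
\begin{equation}
\label{eq:div}
\dive\Big(\frac{\D u}{\Psi^3+m}\Big)
=\frac{3u}{\Psi^3+m}\,\Big(1-\frac{|\D u|^2}{w(\Psi)^2}\Big)\geq0\,.
\end{equation}
We integrate over the compact set $\{u\leq t\}$ and let $t\to+\infty$. The ratios
$\Psi/u$ and $|\D u|/u$ tend uniformly to $1$, and the area elements of $\{u=t\}$
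are related by $d\sigma_g=u^2d\sigma_{\bar g}$. The flux through $\{u=t\}$
therefore tends to $|\pa M_\infty|_{\hat g}$, and
$$
|\pa M_\infty|_{\hat g}
=\int_{\pa M}\frac{|\D u|}{a^2k}
+\int_M\dive\Big(\frac{\D u}{\Psi^3+m}\Big)\,\geq\,\frac{|S|}{a^2}\,.
$$
In case of equality~\eqref{eq:div} vanishes identically, that is,
$|\D u|\equiv w(\Psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Gauss--Bonnet,
$|\pa M_\infty|_{\hat g}=-2\pi\chi(\pa M_\infty)\leq-2\pi\chi(S)$. Thus both
inequalities in~\eqref{eq:chain} are equalities, and $|\D u|\equiv w(\Psi)$. It
follows that $U=M\setminus\pa M$, $\Phi=\Psi$ and $P\equiv0$. Now~\eqref{eq:key}
gives $T=g+\mu(g-3\,\nu\otimes\nu)$, on all of $M$ by continuity. In particular,
\begin{equation}
\label{eq:rigid}
T(\nu,\nu)=w'(\Psi)\,,\qquad T=\frac{w(\Psi)}{\Psi}\,g\quad\text{on }\nu^\perp .
\end{equation}
As $u$ is proper and has no critical points, the flow of $\D u/|\D u|^2$
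identifies $M$ with $[0,+\infty)\times\pa M$. Since $M$ is connected,
$\pa M=S$. Write $g=w(\Psi)^{-2}du\otimes du+g_u$, where $g_u$ is a family of
metrics on $S$. By~\eqref{eq:rigid} and~\eqref{eq:psi},
$$
\pa_u\,g_u=\frac{2\,\D^2u|_{\nu^\perp}}{|\D u|^2}
=\frac{2u}{\Psi\,w(\Psi)}\,g_u=\frac2\Psi\,\frac{d\Psi}{du}\,g_u\,.
$$
Hence $g_u=\Psi^2g_\Sigma$ with $g_\Sigma=a^{-2}g_0$, and using~\eqref{eq:psi}
once more we obtain
$$
g=\frac{d\Psi\otimes d\Psi}{u^2}+\Psi^2g_\Sigma\,,\qquad
u^2=-1+\Psi^2-\frac{2m}{\Psi}\,.
$$
By~\eqref{eq:gauss} and~\eqref{eq:rigid} the curvature of $g_0$ is
$-w'(a)=-a^{-2}$, so that of $g_\Sigma$ is $-1$. This is the Kottler
solution~\eqref{eq:kottler} with $\kappa=-1$ and mass $m$, and $m$ has the sign
of $k-1$.
\end{proof}

\section{Further comments}
\label{sec:comments}

\subsection{The sign of the mass}
There is a simple reason why~\eqref{eq:key} has no zeroth order term. On the
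Kottler solution with mass $m$ and any curvature $\kappa\leq-1$, one still has
$|\D u|=w(r)$. Hence $\Phi=r$, and $P$ is the constant $-1-\kappa$. Every
nonnegative value of $P$ thus corresponds to an exact solution, and at a positive
maximum of $P$ we are comparing $(M,g,u)$ with the member of this family that
touches it. The difference $W-W_0(u)$ is not constant on these solutions, unless
$m=0$ or $\kappa=-1$.

\subsection{The remaining hypotheses}
For an arbitrary conformal infinity, Lemma~\ref{lem:infinity} shows that $P$
tends to $-1-\kappa_{\hat g}$. Propositions~\ref{pro:grad} and~\ref{pro:area}
therefore hold, with the same proofs, for every $k>0$ as soon as
$\kappa_{\hat g}\geq-1$. For $k\leq1$ this was observed
in~\cite[Subsection~5.2]{Bor}. When $\kappa_{\hat g}\equiv-1$,
inequality~\eqref{eq:chain} shows that $\chi(S)\geq\chi(\pa M_\infty)$ always
holds, and Theorem~\ref{thm:main} describes the case of equality. Our argument
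does not decide whether the strict inequality can occur. We have also not
considered degenerate horizons, for which we refer
to~\cite[Subsection~5.1]{Bor}.

\end{document}
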